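\documentclass{amsart}
\usepackage{amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{fact}[equation]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{observation}[equation]{Observation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbQ}{\mathbb{Q}}
\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\vcd}{\mathrm{vcd}}
\newcommand{\vc}{\mathrm{vc}}
\newcommand{\dprk}{\mathrm{dp}}
\newcommand{\card}{\mathrm{card}}
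\newcommand{\Sh}{\mathrm{Sh}}

\begin{document}
\title{VC density and dp-rank over valued fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the VC density function of every valued field. If the field has finite dp-rank $r$, then $n$ members of a definable family realize $O(n^{rk})$ $0/1$ patterns on a variety of dimension $k$, and this exponent is optimal. Thus the bound $O(n^k)$, proved by Basu and Patel for algebraically closed valued fields, holds precisely for the dp-minimal valued fields. For formulas in $k$ variables over $\bbQ_p$, this lowers the exponent $2k-1$ of Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko to $k$.

The main step is a partition of the variety into $O(n^k)$ parts, on each of which $n$ given polynomials simultaneously behave like monomials. It rests on a linear algebra argument, which also shows that $n$ valuative inequalities of degree $d$ in $k$ variables realize at most $\binom{nd+k}{k}$ patterns over any valued field.
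\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this article we find the optimal exponent for the number of $0/1$ patterns of definable families over an arbitrary valued field. Basu and Patel \cite{BP} showed that, if the field is algebraically closed, then $n$ members of a definable family realize $O(n^k)$ patterns on a variety of dimension $k$. We show that in general the exponent is $rk$, where $r$ is the dp-rank of the field. In particular the bound $O(n^k)$ holds over $\bbQ_p$, a case left open in \cite{BP}.

\subsection{Combinatorial definitions}
Let $K$ be an infinite field, possibly with further structure, and let $V\subset\bbA^N_K$ be a closed subvariety. Let $\phi(X;Y)$ be a formula with parameters in $K$, where $X=(X_1,\dots,X_N)$. Given tuples $b_1,\dots,b_n$, the \emph{pattern} of a point $x$ is the vector of truth values of $\phi(x;b_1),\dots,\phi(x;b_n)$.

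\begin{definition}
We write $\chi_{\phi,V}(n)$ for the maximum, over $b_1,\dots,b_n$, of the number of patterns of points of $V(K)$. The \emph{VC-codensity} of $\phi$ and the \emph{VC density function} of the structure are
\[
\vcd(\phi)=\limsup_{n\to\infty}\frac{\log\chi_{\phi,\bbA^N}(n)}{\log n},
\qquad
\vc(N)=\sup_{\phi(X_1,\dots,X_N;Y)}\vcd(\phi).
\]
\end{definition}

\begin{definition}\label{def:dp}
An \emph{ict-array of depth $r$} in the variables $X$ consists of formulas $\phi_1(X;Y),\dots,\phi_r(X;Y)$ with the following property. For every $L$ there are tuples $b_{ia}$ ($1\le i\le r$, $1\le a\le L$) such that, for every $\eta\in\{1,\dots,L\}^r$, some $x$ satisfies
\[
\phi_i(x;b_{ia})\iff a=\eta_i\qquad\text{for all } i,a.
\]
The \emph{dp-rank} of the structure is the supremum of the depths of ict-arrays in one variable. The structure is \emph{dp-minimal} if its dp-rank is $1$.
\end{definition}

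An ict-array of depth $r$ produces $L^r$ patterns from $rL$ sets, so the dp-rank gives a lower bound on VC density. Whether it also gives an upper bound is a question going back to \cite{ADHMS1,KOU}.

\subsection{Brief history}
R\'onyai, Babai and Ganapathy \cite{RBG} proved by linear algebra that $n$ polynomials of degree at most $d$ in $k$ variables have at most $\binom{nd+k}{k}$ zero patterns. Aschenbrenner, Dolich, Haskell, Macpherson and Starchenko \cite{ADHMS1} proved $\vc(N)=N$ for weakly o-minimal theories, which include real closed valued fields. They also obtained $\vc(N)\le 2N$ for algebraically closed valued fields of residue characteristic $0$, and $\vc(N)\le 2N-1$ for $\bbQ_p$. Guingona \cite{Gui} proved $\vc(2)=2$ for VC-minimal theories. Basu and Patel \cite{BP} then proved $\vc(N)=N$ for all algebraically closed valued fields, by bounding Betti numbers of semi-algebraic subsets of Berkovich spaces.

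Over $\bbQ_p$ one must also count the patterns of conditions saying that a polynomial takes an $\ell$-th power value. Bobkov \cite{Bob} obtained the optimal exponent for an additive reduct of $\bbQ_p$, and Anderson \cite{And} constructed distal cell decompositions of exponent $3N-2$ for the field. To our knowledge, $2N-1$ has remained the best bound on its VC density.

On the side of dp-rank, Guingona and Hill \cite{GH} showed that it agrees with the variant of VC density in which the parameters form an indiscernible sequence. Johnson classified the dp-minimal fields \cite{Joh1} and then all fields of finite dp-rank \cite{Joh2}. We use his work, together with that of Halevi and Hasson \cite{HH1,HH2} and Jahnke \cite{Jah}, to pass from polynomials to arbitrary formulas. The $p$-adic case needs only classical quantifier elimination.

\medskip
\noindent{\bf Outline of the paper:} The results are stated in \S\ref{sec:main} and proved in \S\ref{sec:proofs}, which begins with a summary of the method. Appendix~\ref{sec:appendix} states the results from the literature on which the proofs depend.

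\section{Main results}\label{sec:main}

\subsection{Model theory of valued fields}
For a valued field $(K,v)$ we write $\cO=\cO_v$ for the valuation ring, $\fm$ for its maximal ideal, $Kv$ for the residue field and $\Gamma$ for the value group. Valuations are additive, with $v(0)=\infty$. The trivial valuation is allowed, so pure fields are included. Formulas are in the language of rings with the relation $v(x)\le v(y)$. This defines the same subsets of $K^N$ as the two-sorted language of \cite{BP}. We write $\dprk(K,v)$ for the dp-rank in this language, and $K^{\times\ell}$ for the group of nonzero $\ell$-th powers.

Throughout, $V\subset\bbA^N_K$ is a closed subvariety of dimension $k$, not necessarily irreducible. Its Hilbert function $H_V(D)$ is the dimension of the image in $K[V]$ of the polynomials of degree at most $D$. Thus $H_V(D)=O(D^k)$.

\subsection{New results}

\begin{theorem}[Bound on the number of patterns]\label{thm:main}
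Let $(K,v)$ be an infinite valued field of finite dp-rank $r$. For every closed subvariety $V\subset\bbA_K^N$ of dimension $k$ and every formula $\phi(X;Y)$ there is a constant $C$ such that
\[
\chi_{\phi,V}(n)\le C\,n^{rk}\qquad\text{for all } n\ge1.
\]
\end{theorem}

The exponent is attained on affine space.

\begin{corollary}[VC density of valued fields]\label{cor:vc}
For every infinite valued field $(K,v)$ and every $N\ge 1$,
\[
\vc(N)=N\cdot\dprk(K,v),
\]
where both sides may be infinite. In particular, the bound $\chi_{\phi,V}(n)=O(n^{\dim V})$ holds for all $\phi$ and $V$ if and only if $(K,v)$ is dp-minimal.
\end{corollary}

The dp-minimal valued fields include the algebraically closed ones, as well as $\mathbb{C}((t))$, $\mathbb{R}((t))$, $\bbQ_p((t))$ and the finite extensions of $\bbQ_p$ \cite{Joh1}. We record the last case separately, since its proof uses no classification theorem.

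\begin{corollary}[The $p$-adic case]\label{cor:padic}
Over a finite extension of $\bbQ_p$, every formula satisfies $\chi_{\phi,V}(n)=O(n^{\dim V})$, and $\vc(N)=N$ for all $N$.
\end{corollary}

These results follow from a statement about polynomials over an arbitrary valued field. Call a subgroup $U\subset\cO^\times$ \emph{admissible} if one of the following holds:
\begin{enumerate}[(i)]
\item $U=\cO^\times$;
\item $U$ is the group of positive units for an ordering of $K$ in which $\cO$ is convex;
\item $U=1+\fa$ for an ideal $\fa\subset\fm$ with $\cO/\fa$ finite.
\end{enumerate}
In each case $U$ has finite index in $\cO^\times$. For $t\in(K^\times)^k$ and $m\in\bbZ^k$, we write $t^m$ for the corresponding Laurent monomial.

\begin{theorem}[Simultaneous monomialization]\label{thm:mono}
Let $(K,v)$ be a valued field, $U$ an admissible subgroup and $d\ge1$. There is a constant $C=C_{V,d,U}$ with the following property. Let $F_1,\dots,F_n,G_1,\dots,G_n$ be polynomials of degree at most $d$, and let $S$ be the set of points of $V(K)$ at which none of them vanishes. Then $S$ has a partition into at most $Cn^k$ parts such that, for each part $Z$:
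\begin{enumerate}[(1)]
\item each inequality $v(F_s)\le v(G_s)$ has constant truth value on $Z$;
\item there are $c_s\in K^\times$, $m_s\in\bbZ^k\cap[-C,C]^k$ and a map $t:Z\to(K^\times)^k$ such that
\[
F_s(x)\in c_s\,t(x)^{m_s}\,U\qquad\text{for all } x\in Z \text{ and } 1\le s\le n.
\]
\end{enumerate}
\end{theorem}

For inequalities alone the method gives an explicit constant.

\begin{theorem}[Explicit bound]\label{thm:explicit}
Let $(K,v)$ be a valued field, and let $F_s,G_s$ $(1\le s\le n)$ be polynomials of degree at most $d$. The inequalities $v(F_s)\le v(G_s)$ realize at most $H_V(nd)$ patterns on $V(K)$. In particular, they realize at most $\binom{nd+k}{k}$ patterns on $K^k$.
\end{theorem}

Taking $F_s=0$ recovers the bound of \cite{RBG}. Together with quantifier elimination, Theorem~\ref{thm:explicit} gives an effective form of \cite[Theorem 1]{BP}.

\begin{remark}
Theorem~\ref{thm:main} concerns valued fields without further structure. The proof uses Hilbert functions, and it does not cover analytic or other P-minimal or C-minimal expansions. Nor does it decide whether VC density and dp-rank agree in arbitrary theories.
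\end{remark}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Outline of the methods}
\begin{enumerate}[Step 1.]
\item Suppose that points are sorted according to which polynomial in a list has the smallest valuation. The polynomials that occur are then linearly independent, so the number of classes is bounded by a Hilbert function. This combines the triangular matrix argument of \cite{RBG} with the principle that tropical independence implies linear independence \cite{JP}.

\item At each point we choose a basis among $F_1,\dots,F_n$ in which every $F_s$ expands without cancellation, and we record which terms dominate. The resulting classes are essentially cells of a tropical linear space; see \cite{DW,Spe,DS,Rin} for valuated matroids and the local description of these cells. The key observation is that each class is singled out, as in Step~1, by a polynomial of degree $O(n)$. Hence only $O(n^k)$ classes meet $V$, although the tropical linear space may have dimension much larger than $k$. This leads to Theorem~\ref{thm:mono}.

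\item Over a field of finite dp-rank, formulas reduce to valuative inequalities and membership in multiplicative subgroups. On each part from Theorem~\ref{thm:mono}, the latter become coset conditions in $(K^\times)^k$. We count their patterns by the breadth argument of \cite{ADHMS1,ADHMS2}, and bound the breadth using the relation between subgroups and dp-rank found in \cite{HP,HH1}. This gives $O(n^{k(r-1)})$ patterns on each part.
\end{enumerate}

\subsection{Proof of Theorem~\ref{thm:explicit}}

\begin{definition}
Let $S\subset V(K)$. A map $\pi$ from $S$ onto a finite set $\Pi$ is a \emph{selector of degree $D$} if there are a total order on $\Pi$ and polynomials $g_\sigma$ ($\sigma\in\Pi$) of degree at most $D$ with the following property. For every $x\in S$, we have $g_{\pi(x)}(x)\ne0$, and $\pi(x)$ is the least $\sigma$ that minimizes $v(g_\sigma(x))$.
\end{definition}

The restriction of a selector to a subset is a selector onto its image. If $\pi,\pi'$ are selectors on $S$ of degrees $D,D'$, then $(\pi,\pi')$ is a selector of degree $D+D'$ onto its image: use the products $g_\sigma g'_{\sigma'}$ and the lexicographic order. If $F,G$ have degree at most $d$ and no zeros on $S$, then the truth value of $v(F)\le v(G)$ is a selector of degree $d$, given by the ordered list $F,G$.

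\begin{lemma}\label{lem:selector}
A selector of degree $D$ takes at most $H_V(D)$ values.
\end{lemma}

\begin{proof}
Choose $x_\sigma$ with $\pi(x_\sigma)=\sigma$ for each $\sigma\in\Pi$. The matrix
\[
\bigl(g_\tau(x_\sigma)/g_\sigma(x_\sigma)\bigr)_{\sigma,\tau\in\Pi}
\]
has entries in $\cO$. Its diagonal entries are $1$, and its entries with $\tau<\sigma$ lie in $\fm$. So its determinant is a unit, and the $g_\tau$ are linearly independent in $K[V]$.
\end{proof}

On a finite set, zeros can be removed by a perturbation.

\begin{observation}\label{obs:zeros}
Suppose $v$ is nontrivial and $U$ is admissible. Then $U\supset1+\fa$ for some nonzero ideal $\fa\subset\fm$. Given a finite set $S\subset V(K)$ and finitely many polynomials $P$, choose $\eps\ne0$ lying in $P(x)\fa$ whenever $x\in S$ and $P(x)\ne0$. The polynomials $P+\eps$ have no zeros on $S$. For any $P,Q$ among the given polynomials and any subgroup $A$ with $U\subset A\subset K^\times$, we have on $S$
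\begin{align*}
v(P)\le v(Q)&\iff v(P+\eps)\le v(Q+\eps),\\
P\in A&\iff P+\eps\in A\ \text{ and }\ v(P+\eps)<v(\eps).
\end{align*}
\end{observation}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
Extending $K$ does not increase $H_V$, so we may assume that $v$ is nontrivial. Choose a finite set $S\subset V(K)$ realizing all the patterns. By Observation~\ref{obs:extension@} below we need not worry about zeros; precisely, by Observation~\ref{obs:zeros} we may assume that no $F_s$ or $G_s$ has a zero on $S$. The pattern is then a tuple of $n$ selectors of degree $d$, hence a selector of degree $nd$. Apply Lemma~\ref{lem:selector}.
\end{proof}

\begin{observation}\label{obs:extension@}
The perturbation in Observation~\ref{obs:zeros} changes only constant terms. Although $\eps$ depends on $S$, any bound that depends only on the number and degrees of the polynomials is therefore unaffected.
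\end{observation}

\subsection{Proof of Theorem~\ref{thm:mono}}
We first show that, over an ordered field, signs can be recorded along with a selector at the cost of a constant factor.

\begin{lemma}\label{lem:signs}
Suppose $K$ is ordered and $\cO$ is convex. Let $\pi$ be a selector of degree $D\ge1$ on $S$. Let $F_1,\dots,F_n$ have no zeros on $S$ and satisfy $\sum_s\deg F_s\le D$. Then the map
\[
x\mapsto\bigl(\pi(x),\operatorname{sign}F_1(x),\dots,\operatorname{sign}F_n(x)\bigr)
\]
takes at most $C_VD^k$ values on $S$, where $C_V$ depends only on $V$.
\end{lemma}

\begin{proof}
We may assume that $S$ is finite and that $\Pi=\{1,\dots,M\}$ with the usual order. The ratios $g_\tau(x)/g_{\pi(x)}(x)$, for $x\in S$ and $\tau\in\Pi$, lie in $\cO$. Let $T\in\cO$ be $2M$ times the largest of their absolute values, so that $T\ge1$. Put
\[
h_\tau=(T^{-\tau}g_\tau)^2,\qquad \Theta=2\sum_\tau h_\tau^2-\Bigl(\sum_\tau h_\tau\Bigr)^2.
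\]
Let $x\in S$, $\sigma=\pi(x)$ and $\tau\neq\sigma$. Then
\[
\bigl|T^{\sigma-\tau}g_\tau(x)/g_\sigma(x)\bigr|\le \frac1{2M}.
\]
For $\tau>\sigma$ this follows from the choice of $T$. For $\tau<\sigma$ the left side lies in $\fm$, and it follows from the convexity of $\cO$. Hence $\sum_{\tau\ne\sigma}h_\tau(x)\le h_\sigma(x)/4$, and
\[
\Theta(x)\ge(2-25/16)\,h_\sigma(x)^2>0.
\]

Let $R$ be the real closure of $K$. At a point of $V(R)$ where $\max_\tau h_\tau$ is attained twice,
\[
2\sum_\tau h_\tau^2\le 2\bigl(\max_\tau h_\tau\bigr)\sum_\tau h_\tau\le\Bigl(\sum_\tau h_\tau\Bigr)^2,
\]
so $\Theta\le0$ there.

Consider a semi-algebraically connected component of
\[
\{x\in V(R):(\Theta F_1\cdots F_n)(x)\ne0\}
\]
that meets $S$. On it $\Theta>0$, so the index of the largest $h_\tau$ is unique, and therefore constant. At points of $S$ this index is $\pi(x)$. The signs of the $F_s$ are also constant on the component. Since $\deg(\Theta F_1\cdots F_n)\le5D$, Fact~\ref{fact:BB} gives the bound.
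\end{proof}

Now fix $F_s,G_s$ and $S$ as in Theorem~\ref{thm:mono}, and assume $S\ne\emptyset$. Let $E$ be the linear span of $F_1,\dots,F_n$ in $K[X]$, and let
\[
e=\dim E\le\binom{N+d}{d}.
\]
Call $I\subset\{1,\dots,n\}$ a \emph{basis} if $(F_i)_{i\in I}$ is a basis of $E$. Let $\Delta_I\in K^\times$ be the determinant of $(F_i)_{i\in I}$ with respect to one fixed basis of $E$, and set
\[
\omega_I=\Delta_I\prod_{s\notin I}F_s.
\]
This polynomial has degree at most $nd$ and no zeros on $S$. A basis $I$ is \emph{optimal at $x\in S$} if it minimizes $v(\omega_I(x))$ among all bases.

For a basis $I$, write $F_s=\sum_{i\in I}c_{si}F_i$, where the coefficients $c_{si}\in K$ depend on $I$. If $c_{si}\ne0$, then $I[i\to s]=(I\setminus\{i\})\cup\{s\}$ is a basis, and Cramer's rule gives
\begin{equation}\label{eq:cramer}
\frac{\omega_{I[i\to s]}}{\omega_I}=\pm\frac{c_{si}F_i}{F_s}.
\end{equation}
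So if $I$ is optimal at $x$, then $v(c_{si}F_i(x))\ge v(F_s(x))$ for all $s$ and $i$. By the ultrametric inequality,
\begin{equation}\label{eq:min}
v(F_s(x))=\min_{i\in I}v(c_{si}F_i(x))\qquad\text{for all } s.
\end{equation}
In this situation put
\[
\cD(I,x)=\{(s,i)\in\{1,\dots,n\}\times I: v(c_{si}F_i(x))=v(F_s(x))\}.
\]
Every $s$ occurs in some pair of $\cD(I,x)$, and $(i,i)\in\cD(I,x)$ for all $i\in I$. By \eqref{eq:cramer}, $(s,i)\in\cD(I,x)$ if and only if $c_{si}\ne0$ and $I[i\to s]$ is optimal at $x$.

Fix a total order on the bases. The \emph{profile} of $x\in S$ is the pair $(I,\cD(I,x))$, where $I$ is the least basis that is optimal at $x$.

\begin{proposition}\label{prop:profile}
The profile is a selector of degree $e^2nd$ on $S$.
\end{proposition}

\begin{proof}
Let $\sigma=(I,\cD)$ be the profile of some point. For $i,j\in I$, choose $s(i,j)$ to minimize $v(c_{sj}/c_{si})\in\Gamma\cup\{\infty\}$ among the $s$ with $(s,i)\in\cD$. When $i=j$ all these values are $0$, and we choose $s(i,i)=i$. Define
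\begin{equation}\label{eq:z}
g_\sigma=\prod_{i,j\in I}\omega_{I[i\to s(i,j)]},
\qquad
z_{ij}=\frac{c_{s(i,j),j}\,F_j}{c_{s(i,j),i}\,F_i}.
\end{equation}
Then $\deg g_\sigma\le e^2nd$. By the choice of $s(i,j)$, there are constants $\lambda_{sij}\in\cO$ such that
\begin{equation}\label{eq:expand}
F_s=c_{si}F_i\sum_{j\in I}\lambda_{sij}z_{ij}\qquad\text{for all }(s,i)\in\cD.
\end{equation}
(If $z_{ij}=0$, then $c_{sj}=0$ for all these $s$, and we take $\lambda_{sij}=0$.)

Let $x\in S$ and put $\mu=\min_Jv(\omega_J(x))$, the minimum being over all bases. Then $v(g_\sigma(x))\ge e^2\mu$, with equality if and only if all the bases $I[i\to s(i,j)]$ are optimal at $x$. In particular, equality holds if $\sigma$ is the profile of $x$.

Suppose that equality holds. Taking $i=j$ shows that $I$ is optimal at $x$. Hence $(s(i,j),i)\in\cD(I,x)$ for all $i,j$, and \eqref{eq:min} gives
\begin{equation}\label{eq:integral}
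z_{ij}(x)\in\cO\qquad\text{for all } i,j\in I.
\end{equation}
For any $(s,i)\in\cD$, we now get $v(F_s(x))\ge v(c_{si}F_i(x))$ from \eqref{eq:expand}, and the reverse inequality from \eqref{eq:min}. Thus $\cD\subset\cD(I,x)$.

Order the profiles first by their bases, then by decreasing cardinality of $\cD$, breaking any remaining ties arbitrarily. Let $(I',\cD')$ be the profile of $x$. If $\sigma=(I,\cD)$ minimizes $v(g_\sigma(x))$, then $I$ is optimal at $x$, so $I'\le I$. If moreover $I'=I$, then $\cD\subset\cD'$. So $(I',\cD')$ is the least minimizer.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mono}]
All implied constants depend only on $V$, $d$ and $U$. Let $\pi(x)$ consist of the profile of $x$ and the truth values of the $n$ inequalities. By Proposition~\ref{prop:profile}, $\pi$ is a selector of degree $(e^2+1)nd$.

\smallskip
\noindent\emph{Reduction to a basis.}
We claim that $S$ has a partition into $O(n^k)$ parts with two properties. First, $\pi$ is constant on each part. Second, if $(I,\cD)$ is the profile on a part and $(s,i)\in\cD$, then the values of $F_s/F_i$ on that part lie in one coset of $U$.

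Note that $v(F_s/F_i)=v(c_{si})$ is constant on each fiber of $\pi$. So if $U=\cO^\times$, the fibers of $\pi$ will do, by Lemma~\ref{lem:selector}. If $U$ is the group of positive units, we subdivide them by the signs of the $F_s$ and use Lemma~\ref{lem:signs}.

If $U=1+\fa$, we subdivide each fiber by the residues modulo $\fa$ of the $e^2$ functions $z_{ij}$. These take values in $\cO$ by \eqref{eq:integral}, so each fiber gives at most $\card(\cO/\fa)^{e^2}$ parts. On each part the unit $F_s/(c_{si}F_i)$ is constant modulo $\fa$, by \eqref{eq:expand}. This proves the claim.

Property (1) now holds. Since every $s$ occurs in $\cD$, it remains to divide each part into $O(1)$ sets on which (2) holds for the polynomials $F_i$, $i\in I$.

\smallskip
\noindent\emph{Reduction to $k$ parameters.}
We use the argument behind the dimension bound of Bieri and Groves \cite{BG}. Choose $q$ with $\binom{q+k+1}{k+1}>H_V(qd)$. For each $J\subset I$ of cardinality $k+1$, fix a nontrivial linear relation on $V$ among the monomials of degree at most $q$ in $(F_i)_{i\in J}$. At every point of $S$, two of the terms with nonzero coefficient have the same valuation. Subdivide so that, for each $J$, one pair of distinct exponents $\alpha_J,\beta_J\in\bbZ^J\subset\bbZ^I$ has this property throughout. This produces $O(1)$ sets.

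Let $Z$ be one of them and fix $x_0\in Z$. For $x\in Z$, the vector
\[
\gamma(x)=\bigl(v(F_i(x)/F_i(x_0))\bigr)_{i\in I}\in\Gamma^I
\]
satisfies $\langle\alpha_J-\beta_J,\gamma(x)\rangle=0$ for all $J$. Let $\Lambda\subset\bbZ^I$ be the group of integer solutions of these equations. The space $\Lambda\otimes\bbQ$ does not project onto any $k+1$ coordinates, so $\Lambda$ has rank at most $k$. Up to numbering of $I$ there are only $O(1)$ possibilities for $\Lambda$. Hence $\Lambda$ is the image of a map $\bbZ^k\to\bbZ^I$ whose matrix has rows $m_i\in\bbZ^k$ of bounded size.

Since $\Gamma$ is torsion-free, the solutions in $\Gamma^I$ form the group $\Lambda\otimes\Gamma$. So for each $x\in Z$ we can choose $t(x)\in(K^\times)^k$ such that
\[
\frac{F_i(x)}{F_i(x_0)\,t(x)^{m_i}}\in\cO^\times\qquad\text{for all } i\in I.
\]
Finally, subdivide $Z$ by the classes of these $e$ units in the finite group $\cO^\times/U$. This gives (2).
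\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Call subgroups $B_1,\dots,B_h$ of an abelian group \emph{independent} if $\bigcap_jB_j$ has infinite index in $\bigcap_{j\ne i}B_j$ for every $i$. An empty intersection means the whole group. No member of an independent family has finite index.

\begin{lemma}\label{lem:cosets}
Let $\cA$ be a finite set of subgroups of an abelian group, and suppose that its independent subsets have at most $\rho$ elements. Then any $n$ cosets of members of $\cA$ realize at most $C_\cA n^\rho$ patterns.
\end{lemma}

\begin{proof}
For an element $t$, let $\cA_t$ be the set of $B\in\cA$ such that $tB$ is one of the given cosets. The pattern of $t$ is determined by $\cA_t$ and the coset $t\bigcap\cA_t$.

Fix one of the finitely many possibilities for $\cA_t$. Choose a minimal $\cB\subset\cA_t$ such that $\bigcap\cA_t$ has finite index in $\bigcap\cB$. By minimality, $\cB$ is independent. The coset $t\bigcap\cB$ is an intersection of $\card(\cB)\le\rho$ of the given cosets, so there are at most $n^\rho$ possibilities for it. Each contains boundedly many cosets of $\bigcap\cA_t$.
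\end{proof}

Let $U$ be admissible. A \emph{$U$-basic condition} is a condition of one of the forms
\[
u(P)\le u(Q)\qquad\text{or}\qquad P\in A,
\]
where $P,Q$ are polynomials over $K$, $u$ is a coarsening of $v$ (possibly $v$ itself), and $A$ is a subgroup with $U\subset A\subset K^\times$. The equation $P=0$ is the condition $v(0)\le v(P)$. For $m\in\bbZ^k$ put
\[
A^{(m)}=\{t\in(K^\times)^k:t^m\in A\}.
\]

\begin{proposition}\label{prop:count}
Let $v$ be nontrivial, and let $\phi(X;Y)$ be a Boolean combination of $U$-basic conditions. Suppose that every independent family of groups $A^{(m)}$, with $A$ occurring in $\phi$ and $m\in\bbZ^k$, has at most $\rho$ members. Then $\chi_{\phi,V}(n)=O(n^{k+\rho})$.
\end{proposition}

\begin{proof}
Substituting $b_1,\dots,b_n$ for $Y$ gives $O(n)$ basic conditions of bounded degree. It suffices to count their joint patterns. Choose a finite set $S\subset V(K)$ realizing all of them.

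Consider a condition $u(P)\le u(Q)$. Choose $c\in K^\times$ such that $v(c)$ is the largest of $0$ and the values $v(P(x)/Q(x))$, where $x$ ranges over the points of $S$ that satisfy the condition and have $P(x)Q(x)\ne0$. Then $u(c)=0$, and on $S$ the condition is equivalent to $v(P)\le v(cQ)$. So we may assume that all the inequalities use $v$. By Observation~\ref{obs:zeros}, after at most doubling the number of conditions, we may also assume that none of the polynomials has a zero on $S$.

Apply Theorem~\ref{thm:mono}, using the pair $(P,Q)$ for each inequality and the pair $(P,1)$ for each condition $P\in A$. On each of the $O(n^k)$ parts the inequalities have constant truth values. A condition $F_s(x)\in A$ becomes $c_st(x)^{m_s}\in A$. Either this never holds, or it says that $t(x)$ lies in a certain coset of $A^{(m_s)}$.

The vectors $m_s$ are bounded, so these groups belong to a finite set that does not depend on $n$, the $b_i$ or the part. Lemma~\ref{lem:cosets} gives $O(n^\rho)$ patterns on each part.
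\end{proof}

We next bound $\rho$. The Shelah expansion $K^{\Sh}$ of the pure field $K$ is recalled in \S\ref{subsec:dp}.

\begin{lemma}\label{lem:breadth}
Let $K$ be an infinite field whose dp-rank as a pure field is at most $r<\infty$. Let $B_1,\dots,B_h\subset(K^\times)^k$ be independent. Suppose that each $B_i$ has the form $A^{(m)}$, where $A=\cO_u^\times K^{\times\ell}$ for some henselian valuation $u$ and some $\ell\ge1$. Then $h\le k(r-1)$.
\end{lemma}

\begin{proof}
Each such $A$ is definable in $K^{\Sh}$. This is clear if $u$ is trivial, and it follows from Fact~\ref{fact:jahnke} if $Ku$ is not separably closed. In the remaining case, $\cO_u^\times$ is divisible by Hensel's lemma and Fact~\ref{fact:HH}(b), so $A=K^{\times\ell}$.

We may assume $h\ge1$. Choose $\ell$ such that every $B_i$ contains $(K^{\times\ell})^k$. Since $B_1$ has infinite index, $K$ is neither algebraically closed nor real closed. By Fact~\ref{fact:johnson}, $K$ has a nontrivial definable valuation $w$.

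Given $L$, choose for each $i$ elements $g_{i1},\dots,g_{iL}\in\bigcap_{j\ne i}B_j$ lying in distinct cosets of $B_i$. For $\eta\in\{1,\dots,L\}^h$ put $g_\eta=\prod_ig_{i\eta_i}$. Choose $\theta\in K^{\times\ell}$ such that $w(\theta)>2|w(c)|$ for every coordinate $c$ of every $g_\eta$. For $\zeta\in\{1,\dots,L\}^k$, the point
\[
t=g_\eta\cdot(\theta^{\zeta_1},\dots,\theta^{\zeta_k})
\]
satisfies
\begin{align*}
t\in g_{ia}B_i&\iff a=\eta_i &&(1\le i\le h),\\
2|w(t_j)-w(\theta^a)|<w(\theta)&\iff a=\zeta_j &&(1\le j\le k).
\end{align*}
This is an ict-array of depth $h+k$ in $k$ variables in $K^{\Sh}$. By Facts~\ref{fact:KOU} and~\ref{fact:shelah}, $h+k\le kr$.
\end{proof}

It remains to reduce formulas to basic conditions. The quantifier elimination of Fact~\ref{fact:HH} involves angular components, which we must remove when the residue field is infinite.

\begin{proposition}\label{prop:normal}
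Let $K$ be a field of finite dp-rank. Let $v$ be a nontrivial henselian valuation whose residue field is finite, algebraically closed or real closed. Suppose that $(K,v)$ is equipped with angular components as in \S\ref{subsec:fields}, and that the resulting structure is $\aleph_1$-saturated.

Then, for every formula $\phi$ of the valued field $(K,v)$, there is an admissible $U$ such that $\phi$ is equivalent to a Boolean combination of $U$-basic conditions. Each group $A$ in this combination has finite index in $K^\times$, or equals $\cO_u^\times K^{\times\ell}$ for a coarsening $u$ of $v$ and some $\ell\ge1$.
\end{proposition}

\begin{proof}
First consider a condition
\begin{equation}\label{eq:theta}
\theta(v(P_1),\dots,v(P_h)),
\end{equation}
where $\theta$ is a formula of the ordered group $\Gamma$ with $\infty$ adjoined. Distinguishing cases, we may assume that no $P_i$ vanishes. An affine function of the $v(P_i)$ with integer coefficients and constant term in $\Gamma$ equals $v(P/Q)$ for suitable polynomials $P,Q$. By Fact~\ref{fact:HH}(a), condition \eqref{eq:theta} is therefore a Boolean combination of conditions
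\[
v(P)\le v(Q),\qquad u(P)=u(Q),\qquad PQ^{\ell-1}\in\cO_u^\times K^{\times\ell},
\]
where $u$ is the coarsening given by a convex subgroup of $\Gamma$. This has the required form for every admissible $U$.

\smallskip
\noindent\emph{Finite residue field.}
By Fact~\ref{fact:HH}(c), it remains to treat the conditions $\ac_j(P)=\xi$. If such a condition can hold, it is equivalent to $P=0$, or to $cP\in\ker(\ac_j)$ for a constant $c$. The kernel has finite index and contains $1+\fm^j$. Take $U=1+\fm^j$ with $j$ large.

\smallskip
\noindent\emph{Infinite residue field.}
If $Kv$ is algebraically closed, let $W=(Kv)^\times$. If $Kv$ is real closed, let $W$ be the group of positive elements of $Kv$. In both cases $W$ is divisible. Put $A=\ac^{-1}(W)$. In the first case $A=K^\times$. In the second, $A$ is the set of positive elements of an ordering of $K$ in which $\cO$ is convex. So $A$ has finite index and $U=A\cap\cO^\times$ is admissible.

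Let $K_0\subset K$ be a countable subfield containing the parameters of $\phi$. Consider the conditions $P=0$, $P\in A$ and \eqref{eq:theta}, with polynomials over $K_0$ and with $\theta$ free of parameters. Suppose that tuples $a,a'$ satisfy the same such conditions. By saturation, it suffices to show that $\phi(a)\iff\phi(a')$.

The assignment $a\mapsto a'$ defines an isomorphism of valued fields $f:K_0(a)\to K_0(a')$ over $K_0$. The induced map $\bar f$ on residue fields preserves the order in the real closed case. By quantifier elimination in $Kv$, it is a partial elementary map of $Kv$. By saturation, we extend $\bar f$ to a partial elementary map on the countable subfield generated by $\ac(K_0(a))$.

The homomorphism
\[
K_0(a)^\times\to(Kv)^\times,\qquad c\mapsto \bar f(\ac(c))/\ac(f(c)),
\]
takes values in $W$ and is trivial on units. So it has the form $c\mapsto\xi(v(f(c)))$, where $\xi$ is a homomorphism from a subgroup of $\Gamma$ to $W$. Since $W$ is divisible, $\xi$ extends to $\Gamma$. Then $\ac'=\ac\cdot(\xi\circ v)$ is another angular component on $K$, and
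\[
\ac'(P(a'))=\bar f(\ac(P(a)))\qquad\text{for every polynomial $P$ over }K_0.
\]

Apply Fact~\ref{fact:HH}(b) to $\phi$, treating its parameters as further variables. Each constituent of the resulting Boolean combination holds at $a$ with respect to $\ac$ if and only if it holds at $a'$ with respect to $\ac'$. The combination is equivalent to $\phi$ for both angular components. Hence $\phi(a)\iff\phi(a')$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Passing to an elementary extension changes neither the dp-rank nor $\chi_{\phi,V}$. So we may assume that $(K,v)$ is $\aleph_1$-saturated. By Fact~\ref{fact:johnson}, $v$ is henselian. From now on we use only this and the fact that the pure field $K$ has dp-rank at most $r$.

\smallskip
\noindent\emph{Refining the valuation.}
The intersection of a chain of henselian valuation rings of $K$ is a valuation ring whose maximal ideal is the union of their maximal ideals. It is henselian by the criterion \cite[Theorem 4.1.3]{EP} that every polynomial $T^j+T^{j-1}+a_{j-2}T^{j-2}+\dots+a_0$, with all $a_i$ in the maximal ideal, has a root. By Zorn's lemma, $v$ has a henselian refinement $w$ with minimal valuation ring. Compositions of henselian valuations are henselian, so $Kw$ has no nontrivial henselian valuation.

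The valuation $w$ is nontrivial. Otherwise $K=Kw$ would be algebraically closed or real closed by Fact~\ref{fact:johnson}, and an $\aleph_1$-saturated field of either kind has a nontrivial henselian valuation.

If $Kw$ is separably closed, it is algebraically closed by Fact~\ref{fact:HH}(b). If not, then $\cO_w$ is definable in $K^{\Sh}$ by Fact~\ref{fact:jahnke}, so $Kw$ has finite dp-rank by Fact~\ref{fact:shelah}. In that case Fact~\ref{fact:johnson} shows that $Kw$ is finite or real closed.

\smallskip
\noindent\emph{Reduction to $v=w$.}
The ring $\cO_v$ is determined by a cut in the value group of $w$. Realizing this cut by an element $\gamma$ in an elementary extension gives $\cO_v=\{c\in K:w(c)\ge\gamma\}$. So $\cO_v$ is externally definable in $(K,w)$, which is NIP by Fact~\ref{fact:HH}(a).

By Fact~\ref{fact:shelah}, the set defined by $\phi(X;Y)$ is the trace on $K$ of a set defined by a formula $\phi^*(X;Y)$ in an elementary extension $(K^*,w)$ of $(K,w)$. Then $\chi_{\phi,V}\le\chi_{\phi^*,V}$, and the pure field $K^*$ still has dp-rank at most $r$. So we may replace $(K,v,\phi)$ by $(K^*,w,\phi^*)$. After a further elementary extension, the hypotheses of Proposition~\ref{prop:normal} hold.

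\smallskip
\noindent\emph{Counting.}
Write $\phi$ as in Proposition~\ref{prop:normal}. If $A$ has finite index, so does every $A^{(m)}$, and such groups do not occur in independent families. Lemma~\ref{lem:breadth} applies to the remaining groups, because coarsenings of henselian valuations are henselian. So Proposition~\ref{prop:count} applies with $\rho=k(r-1)$, and
\[
\chi_{\phi,V}(n)=O\bigl(n^{k+k(r-1)}\bigr)=O(n^{rk}).\qedhere
\]
\end{proof}

\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary~\ref{cor:vc}]
The upper bound is Theorem~\ref{thm:main}. For the lower bound, let $\phi_1,\dots,\phi_r$ be an ict-array in one variable, and put
\[
\phi(X;Y,Z)=\bigvee_{i=1}^r\bigvee_{j=1}^N\bigl(Z_{ij}=1\wedge\phi_i(X_j;Y)\bigr).
\]
With $b_{ia}$ as in Definition~\ref{def:dp}, the $rNL$ conditions $\phi_i(X_j;b_{ia})$ are instances of $\phi$. They realize at least $L^{rN}$ patterns on $K^N$. Hence $\vcd(\phi)\ge rN$ for every finite $r\le\dprk(K,v)$.
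\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:padic}]
By the quantifier elimination of Macintyre \cite{Mac} and Prestel and Roquette \cite{PR}, every formula is equivalent to a Boolean combination of conditions $v(P)\le v(Q)$ and $P\in K^{\times\ell}$. Each $K^{\times\ell}$ has finite index and contains $1+\fm^j$ for large $j$. So Proposition~\ref{prop:count} applies with $\rho=0$. The lower bound $\vc(N)\ge N$ is given by the coordinate hyperplanes $X_j=b$.
\end{proof}

\appendix
\section{Results used in the proofs}\label{sec:appendix}

\subsection{Real algebraic geometry}

\begin{fact}[{Barone and Basu \cite[Theorem 1.1]{BB}}]\label{fact:BB}
Let $R$ be a real closed field, $V\subset\bbA^N_R$ a variety of dimension at most $k$, and $P$ a polynomial of degree at most $D$, where $D\ge1$. Then $\{x\in V(R):P(x)\ne0\}$ has at most $CD^k$ semi-algebraically connected components. The constant $C$ depends only on $N$ and the degrees of equations defining $V$.
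\end{fact}

\subsection{Dp-rank and externally definable sets}\label{subsec:dp}
A structure of finite dp-rank is strongly dependent, and a strongly dependent structure is NIP. A subset of $M^N$ is \emph{externally definable} if it is the trace on $M^N$ of a set definable with parameters in an elementary extension of $M$. The \emph{Shelah expansion} $M^{\Sh}$ has a predicate for each such set.

\begin{fact}[Kaplan, Onshuus and Usvyatsov \cite{KOU}]\label{fact:KOU}
In a structure of dp-rank at most $r<\infty$, every ict-array in $k$ variables has depth at most $kr$.
\end{fact}

\begin{fact}[Shelah \cite{She}]\label{fact:shelah}
If $M$ is NIP, every set definable in $M^{\Sh}$ is externally definable in $M$. Consequently, an ict-array in $M^{\Sh}$ gives one of the same depth in an elementary extension of $M$, and $M^{\Sh}$ has the same dp-rank as $M$.
\end{fact}

\subsection{Fields of finite dp-rank}\label{subsec:fields}

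\begin{fact}[{Johnson \cite[Theorems 1.1 and 1.2]{Joh2}}]\label{fact:johnson}
A valued field of finite dp-rank is henselian. A field of finite dp-rank is finite, algebraically closed or real closed, or has a nontrivial definable henselian valuation.
\end{fact}

\begin{fact}[{Jahnke \cite[Theorem A]{Jah}}]\label{fact:jahnke}
If $u$ is a henselian valuation on $K$ and $Ku$ is not separably closed, then $\cO_u$ is definable in the Shelah expansion of the pure field $K$.
\end{fact}

An \emph{angular component of level $j$} is a homomorphism $\ac_j:K^\times\to(\cO/\fm^j)^\times$ that agrees with reduction on $\cO^\times$. We set $\ac_j(0)=0$ and $\ac=\ac_1$. An $\aleph_1$-saturated valued field has a cross-section, and hence a compatible system of angular components. We use all levels when $Kv$ is finite, and only $\ac$ otherwise.

The next statement collects \cite[Theorems 1 and 2, Proposition 3.4]{HH1} and \cite[Proposition 2.9, Fact 2.13, Corollaries 2.18 and 4.4]{HH2}, numbered as in the arXiv versions.

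\begin{fact}[Halevi and Hasson]\label{fact:HH}
Let $K$ be a strongly dependent field and $v$ a nontrivial henselian valuation on $K$.
\begin{enumerate}[(a)]
\item $(K,v)$ is strongly dependent. Every set definable in the ordered group $\Gamma$ is a Boolean combination of sets defined by
\[
\lambda(\gamma)\le0,\qquad\lambda(\gamma)\in H,\qquad\lambda(\gamma)\in H+\ell\Gamma.
\]
Here $\lambda$ is affine with integer coefficients and constant term in $\Gamma$, $H$ is a convex subgroup, and $\ell\ge1$.

\item Suppose $Kv$ is infinite. Then $Kv$ is perfect, and if it has characteristic $p>0$, every element of $\cO^\times$ is a $p$-th power. Every parameter-free formula of $(K,v)$ is equivalent to a Boolean combination of conditions
\[
P=0,\qquad\theta(v(P_1),\dots,v(P_h)),\qquad\psi(\ac(P_1),\dots,\ac(P_h)).
\]
Here the polynomials have integer coefficients, $\theta$ is a formula of $\Gamma\cup\{\infty\}$, and $\psi$ is a formula of the field $Kv$. The same combination works for every angular component on $K$: the elimination holds in the theory $T_1$ of \cite{HH2}, whose axioms concern only the valued field.

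\item Suppose $Kv$ is finite. Then all the rings $\cO/\fm^j$ are finite. Given a compatible system of angular components, every formula is equivalent to a Boolean combination of conditions
\[
P=0,\qquad\theta(v(P_1),\dots,v(P_h)),\qquad\ac_j(P)=\xi,
\]
where parameters are allowed and $\xi\in\cO/\fm^j$.
\end{enumerate}
\end{fact}

\begin{thebibliography}{99}

\bibitem{And} A.~Anderson, \emph{Combinatorial bounds in distal structures}, arXiv:2104.07769.

\bibitem{ADHMS1} M.~Aschenbrenner, A.~Dolich, D.~Haskell, D.~Macpherson and S.~Starchenko, \emph{Vapnik--Chervonenkis density in some theories without the independence property, I}, Trans. Amer. Math. Soc. \textbf{368} (2016), 5889--5949.

\bibitem{ADHMS2} M.~Aschenbrenner, A.~Dolich, D.~Haskell, D.~Macpherson and S.~Starchenko, \emph{Vapnik--Chervonenkis density in some theories without the independence property, II}, Notre Dame J. Form. Log. \textbf{54} (2013).

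\bibitem{BB} S.~Barone and S.~Basu, \emph{Refined bounds on the number of connected components of sign conditions on a variety}, Discrete Comput. Geom. \textbf{47} (2012).

\bibitem{BP} S.~Basu and D.~Patel, \emph{VC density of definable families over valued fields}, J. Eur. Math. Soc. \textbf{23} (2021); arXiv:1804.06429.

\bibitem{BG} R.~Bieri and J.~R.~J.~Groves, \emph{The geometry of the set of characters induced by valuations}, J. Reine Angew. Math. \textbf{347} (1984).

\bibitem{Bob} A.~Bobkov, \emph{Computations of Vapnik--Chervonenkis density in various model-theoretic structures}, Ph.D. thesis, UCLA, 2017.

\bibitem{DS} M.~Develin and B.~Sturmfels, \emph{Tropical convexity}, Doc. Math. \textbf{9} (2004).

\bibitem{DW} A.~Dress and W.~Wenzel, \emph{Valuated matroids}, Adv. Math. \textbf{93} (1992).

\bibitem{EP} A.~J.~Engler and A.~Prestel, \emph{Valued fields}, Springer, 2005.

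\bibitem{Gui} V.~Guingona, \emph{On VC-density in VC-minimal theories}, arXiv:1409.8060.

\bibitem{GH} V.~Guingona and C.~D.~Hill, \emph{On VC-density over indiscernible sequences}, arXiv:1108.2554.

\bibitem{HH1} Y.~Halevi and A.~Hasson, \emph{Strongly dependent ordered abelian groups and henselian fields}, Israel J. Math. \textbf{232} (2019); arXiv:1706.03376.

\bibitem{HH2} Y.~Halevi and A.~Hasson, \emph{Eliminating field quantifiers in strongly dependent henselian fields}, Proc. Amer. Math. Soc. \textbf{147} (2019); arXiv:1707.03188.

\bibitem{HP} Y.~Halevi and D.~Palac\'in, \emph{The dp-rank of abelian groups}, J. Symb. Log. \textbf{84} (2019).

\bibitem{Jah} F.~Jahnke, \emph{When does NIP transfer from fields to henselian expansions?}, arXiv:1607.02953.

\bibitem{JP} D.~Jensen and S.~Payne, \emph{Tropical independence I: Shapes of divisors and a proof of the Gieseker--Petri theorem}, Algebra Number Theory \textbf{8} (2014).

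\bibitem{Joh1} W.~Johnson, \emph{The classification of dp-minimal and dp-small fields}, J. Eur. Math. Soc. \textbf{25} (2023).

\bibitem{Joh2} W.~Johnson, \emph{Dp-finite fields VI: the dp-finite Shelah conjecture}, arXiv:2005.13989.

\bibitem{KOU} I.~Kaplan, A.~Onshuus and A.~Usvyatsov, \emph{Additivity of the dp-rank}, Trans. Amer. Math. Soc. \textbf{365} (2013).

\bibitem{Mac} A.~Macintyre, \emph{On definable subsets of $p$-adic fields}, J. Symb. Log. \textbf{41} (1976).

\bibitem{PR} A.~Prestel and P.~Roquette, \emph{Formally $p$-adic fields}, Lecture Notes in Math. 1050, Springer, 1984.

\bibitem{Rin} F.~Rinc\'on, \emph{Local tropical linear spaces}, Discrete Comput. Geom. \textbf{50} (2013).

\bibitem{RBG} L.~R\'onyai, L.~Babai and M.~K.~Ganapathy, \emph{On the number of zero-patterns of a sequence of polynomials}, J. Amer. Math. Soc. \textbf{14} (2001).

\bibitem{She} S.~Shelah, \emph{Dependent first order theories, continued}, Israel J. Math. \textbf{173} (2009).

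\bibitem{Spe} D.~Speyer, \emph{Tropical linear spaces}, SIAM J. Discrete Math. \textbf{22} (2008).

\end{thebibliography}
\end{document}
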